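\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{de}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\htt}{ht}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{On the arithmetic theta series of unitary Shimura varieties: the case of odd rank}
\author{Claude}
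\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the special cycles of a unitary Shimura variety, together with their morphisms to a CM abelian variety, are the Fourier--Jacobi coefficients of a modular form on $U(r+1,r)$ with values in a Chow group. This holds over every CM field. It makes unconditional the arithmetic theta lifting in odd rank proposed by Liu. In particular it attaches cycles modulo rational equivalence to Picard modular forms, compatibly with the Hecke operators.
\end{abstract}

\tableofcontents

\section{Introduction}

Wildeshaus \cite{Wi} and Clo\^itre \cite{Cl} attach motives to automorphic forms on Picard surfaces and Picard varieties. Their construction has to pass from Chow motives to Grothendieck motives, because Hecke idempotents are only known to exist modulo homological equivalence. The Chow groups, which are the subject of the Beilinson--Bloch conjectures, are lost at this step.

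Kudla's program offers another way to reach them. If a generating series of special cycles is a modular form with values in a Chow group, then its Petersson product with a cusp form is a cycle on which the Hecke operators act in the expected way. No idempotent is needed.

For the groups $U(r,r)$ this modularity is now a theorem. It was proved in cohomology by Kudla and Millson \cite{KM}. Liu \cite{Liu11}, building on \cite{Bor,Zh,YZZ}, proved it for divisors and reduced the general case to a question of convergence. Following Bruinier and Raum \cite{BR}, that question was answered by Pollack \cite{Po26} over imaginary quadratic fields and by Raum \cite{Ra} over all CM fields. The resulting cycles enter the inner product formula of Li and Liu \cite{LL}.

Picard modular forms live on a unitary group in three variables, so they are outside this theory. For an odd number of variables, Liu \cite{LiuMix} proposed a \emph{mixed} arithmetic theta lifting, in which special cycles are combined with morphisms to a CM abelian variety $A$ (see also \cite{Liu26} for recent work on motivic generating functions). It requires modularity on $U(r+1,r)$. To our knowledge this had not been established in the Chow group, even for $r=1$.

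We prove it here (theorem \ref{main}). Let $X$ be the Shimura variety of a hermitian space of dimension $n\geq r+2$ over a CM field, of signature $(n-1,1)$ at one place and definite at the others. Then the mixed generating series is a holomorphic modular form on $U(r+1,r)$ with values in $\CH^{r+1}(X\times A)$. There is no condition on the field or on the level. For $r=1$ we obtain Chow-valued modular forms on the Picard varieties of \cite{Cl}, up to the passage from unitary similitudes to unitary groups.

The main difficulty is the case $r=1$. The group has rank one and its domain is not a tube, so the convergence theorems quoted above do not apply. Moreover, the modularity of divisors only gives information along countably many subdomains of half the dimension. We overcome this in two steps. First, we bound the Fourier--Jacobi coefficients at torsion points, and we deduce a bound everywhere by Diophantine approximation and the maximum principle. Second, we show that at one CM point the series is a product of two divisors coming from an abelian variety. An identity between such products gives the missing functional equation at this point. The orbit of the point under a torus is maximally totally real, so the equation holds everywhere.

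Several ingredients are borrowed. Quantitative Sturm bounds as a tool for convergence are due to Pollack \cite{Po24,Po26}, and specialization to torsion points is used in \cite{BR,Ra}. The reduction of proposition \ref{partial} follows Zhang \cite{Zh}. Proposition \ref{divisor} refines a cohomological identity of \cite{BMM}, and is close to the doubling formula for CM data of \cite{LiuFJ}.

We do not construct Chow motives for Picard modular forms. Nor do we compute the heights of our cycles, which are expected to be central derivatives of $L$-functions when $n=2r+1$.\newline

Section 2 studies the morphisms from $X$ to $A$. Section 3 defines the generating series and proves its modularity. Section 4 gives the consequences for automorphic forms.\newline

\textbf{Notations: }$E$ is a CM field, $F$ its maximal totally real subfield, $d=[F:\Q]$, and $\A$ the ring of ad\`eles of $F$. The letter $\sigma$ runs through the real places of $F$, and $\sigma_1$ is one of them. For a group $G$ over $F$ we write $G(\R)$ for $G(F\otimes\R)$. We put $\Nm y=\prod_\sigma y_\sigma$ and, for a hermitian matrix $T$, $\Tr T=\sum_\sigma\tr T_\sigma$ and $T[a]=a^*Ta$. A family of positive numbers $(y_\sigma)$ is \emph{balanced} if all the ratios $y_\sigma/y_{\sigma'}$ are bounded by a fixed constant.

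Varieties are over $\C$. Cohomology groups, Chow groups, Picard groups and groups of morphisms to an abelian variety are tensored with $\C$.

\section{Unitary Shimura varieties}

We call a hermitian space $V$ over $E$ \emph{admissible} if $\dim V\geq2$, its signature at $\sigma_1$ is $(\dim V-1,1)$, and it is positive definite at the other places. Let $D(V)$ be the ball of negative lines at $\sigma_1$. For a neat compact open subgroup $K$, let
$$X_K(V)=U(V)(F)\backslash D(V)\times U(V)(\A_f)/K.$$
We write $X(V)$ for the tower. The groups attached to it are direct limits under pull-back, and $U(V)(\A_f)$ acts on them.

Suppose that $V=U\oplus V'$, with $U$ totally positive and $V'$ admissible. For $h\in U(V)(\A_f)$, right translation by $h$ gives a finite morphism
$$i_h:X_{K_h}(V')\rightarrow X_K(V),\qquad K_h=U(V')(\A_f)\cap hKh^{-1}.$$
We denote by $\mathfrak{c}$ the first Chern class of the dual of the tautological line bundle.\newline

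Let $L$ and $L^-$ be the hermitian lines $\langle1\rangle$ and $\langle-1\rangle$, and let $H=L^-\oplus L$. Fix a non-trivial character $\psi$ of $F\backslash\A$. Fix also a non-zero totally imaginary element of $E$, which turns hermitian forms into skew-hermitian ones. Let $\mu$ be a conjugate symplectic Hecke character of $E$ of weight one: its infinite components are $(z/|z|)^{\pm1}$.

Let $V$ be any hermitian space and $W$ an orthogonal sum of copies of $L$ and $L^-$. We have the Weil representation $\omega_{V,W}$ of $U(W)(\A)\times U(V)(\A)$, its finite part $\omega^f_{V,W}$, and the theta distribution $\theta_{V,W}$, which is invariant under rational points. We use the splitting character $\mu^{\dim V}$ for $U(W)$. For $U(V)$ we use one factor $\mu$ for each copy of $L$ and one factor $\mu^{-1}$ for each copy of $L^-$. Then $\omega$ and $\theta$ turn orthogonal sums in either variable into tensor products \cite{HKS}. At infinity we normalize these identifications by the vacuum vectors of the Fock models. As a representation of $U(V)(\A)$, $\omega_{V,L^-}$ is the complex conjugate of $\omega_{V,L}$.

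For $U$ positive definite at infinity, let $v_U$ be the vacuum vector of $\omega_{U,L}$. We choose the signs of $\mu$ so that the unitary group of $U$ fixes $v_U$.

For $V$ admissible there is an invariant $1$-form $\varphi_V$ on $D(V)$ with values in the infinite part of $\omega_{V,L}$. It is the vacuum at $\sigma\neq\sigma_1$. At $\sigma_1$ it is $\sum_{\alpha<\dim V}z_\alpha\otimes\xi_\alpha$, where the $z_\alpha$ are the Fock variables of the positive part of $V$ and the $\xi_\alpha$ are the corresponding cotangent vectors. Parts (a) and (b) below are in \cite{KM} and \cite{BMM}, and part (c) is \cite[theorem 3.5]{Liu11}.

\begin{theo}\label{known}
Let $V$ be admissible.\\
(a) The form $\varphi_V$ is closed. The group $U(L)(\R)$ acts on it as on the vacuum of a positive space of the same dimension. If $V=U\oplus V'$ as above, its restriction to $D(V')$ is $v_U\otimes\varphi_{V'}$.\\
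(b) The form $(\varphi_V\wedge\overline{\varphi}_V)^{\wedge r}$ is a non-zero multiple of the Kudla--Millson form with values in $\omega_{V,H^r}$. If $\dim V\geq r+2$, the theta series of the latter represents the cohomology class of Kudla's generating series $Z^{\mathrm{Ku}}(g,\phi)=\sum_TZ^{\mathrm{Ku}}_T(g,\phi)$ of special cycles of codimension $r$. Here $g\in U(H^r)(\A)$ and $\phi\in\omega^f_{V,H^r}=\mathcal{S}(V(\A_f)^r)$.\\
(c) If $r=1$ and $\dim V\geq3$, the image of $Z^{\mathrm{Ku}}(g,\phi)$ under any linear form on $\Pic(X(V))$ converges absolutely to a holomorphic automorphic form on $U(H)$.
\end{theo}

In case (c) the coefficients span a finite-dimensional space, so $Z^{\mathrm{Ku}}(g,\phi)$ is an element of $\Pic(X(V))$.

For $\phi\in\omega^f_{V,L}$, let $\theta_V(\phi)\in H^1(X(V))$ be the class of the theta series of $\varphi_V\otimes\phi$. If $\dim V\geq3$, the first cohomology group of $X_K(V)$ is that of its toroidal compactification, because the boundary divisors, if any, are disjoint and have negative normal bundles. It is described by Liu \cite[theorem 1.1, section 4 and appendix D]{LiuFJ}.

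\begin{theo}\label{albanese}
Let $V$ be admissible of dimension $n\geq3$. Then $H^1(X(V))$ is a direct sum of subrepresentations indexed by the conjugate symplectic characters $\mu'$ of weight one, with the following properties.\\
(a) The summand of index $\mu'$ is a direct sum of irreducible Weil representations $\omega(\mu',\varepsilon,\chi)$, with splitting character $\mu'$ and central character $\chi$ of finite order. At a split place $v$, such a representation is unitarily induced from the character $(\mu'_v\circ\det)\boxtimes\chi_v\mu_v'^{\,1-n}$ of $GL_{n-1}\times GL_1$.\\
(b) For each summand there are an abelian variety $A$ with complex multiplication by a CM field $M$ of degree $2\dim A$, and an eigenvector $\eta\in H^1(A)$ for $M$, such that the summand is spanned by the pull-backs of $\eta$ under morphisms $X_K(V)\rightarrow A$.
\end{theo}

By (a), an irreducible constituent determines its splitting character. So the image of $\theta_V$ lies in a single summand. We fix the corresponding pair $(A,\eta)$, and we let $\iota:M\rightarrow\C$ be the character of $\eta$.

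For a smooth variety $Y$, let $\Mor(Y,A)_\iota$ be the $\iota$-eigenspace of $\Mor(Y,A)$. On this space, the kernel of $f\mapsto f^*\eta$ consists of the locally constant elements.

\begin{prop}\label{morphism}
Let $\dim V\geq3$, and let $V=U\oplus V'$ with $U$ totally positive (possibly zero) and $V'$ admissible. There is a unique $U(V')(\A_f)$-equivariant map
$$f_{V'}:\omega^f_{V',L}\rightarrow\Mor(X(V'),A)_\iota$$
such that $f_{V'}(\phi)^*\eta=\theta_{V'}(\phi)$. It satisfies
\begin{equation}\label{restriction}
i_1^*f_V(\phi_U\otimes\phi')=\theta_{U,L}(v_U\otimes\phi_U)\,f_{V'}(\phi').
\end{equation}
\end{prop}
\begin{proof}
The difference of two such maps has locally constant values. By strong approximation it is invariant under $SU(V')(\A_f)$. Take a non-split place $v$ where $V'$ contains a hyperbolic plane. The restriction of $\omega^f_{V',L}$ to the corresponding $SL_2(F_v)$ is a multiple of the Weil representation $\mathcal{S}(E_v)$ of an anisotropic binary form. A linear form on $\mathcal{S}(E_v)$ invariant under the upper unipotent subgroup is a multiple of the evaluation at $0$, and this is not invariant under the diagonal torus. This proves uniqueness.

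We now construct $f_V$. For a given $K$, take a split place where $K$ is hyperspecial, with residue cardinality $q$. The spherical Hecke algebra at this place is central in the Hecke algebra of $K$. It acts on the locally constant morphisms through finitely many characters, each with a Satake parameter of absolute value $q^{(n-1)/2}$. By theorem \ref{albanese}(a), none of them occurs in $H^1(X_K(V))$. So the locally constant morphisms have a unique Hecke-stable complement in $\Mor(X_K(V),A)_\iota$. Since almost any split place can be used, these complements are compatible with change of level and with translations. We lift $\theta_V$ into their union.

Finally, choose $\phi_U$ with $\theta_{U,L}(v_U\otimes\phi_U)=1$, and define $f_{V'}$ by (\ref{restriction}). It has the required property by theorem \ref{known}(a). Uniqueness then gives (\ref{restriction}) for every $\phi_U$.
\end{proof}

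Choose a polarization of $A$ whose Rosati involution induces complex conjugation on $M$. Let $\mathcal{P}\in\Pic(A\times A)$ be the associated Poincar\'e class. The formula $\langle f,f'\rangle=(f,f')^*\mathcal{P}$ defines a bilinear map $\Mor(Y,A)^2\rightarrow\Pic(Y)$. If $f$ has type $\iota$ and $f'$ has type $\overline\iota$, the cohomology class of $\langle f,f'\rangle$ is a fixed non-zero multiple of $f^*\eta\wedge f'^*\overline\eta$.

\begin{de}
For $f\in\Mor(Y,A)_\iota$ we put $\nu(f)=\langle f,\mathrm{pr}_{\overline\iota}\rangle\in\Pic(Y\times A)$, where $\mathrm{pr}_{\overline\iota}$ is the $\overline\iota$-component of the projection $Y\times A\rightarrow A$.
\end{de}

\begin{rem}
The class $\nu(f)$ is a component of the Fourier transform, along $A$, of the graph of $f$. One could therefore work with graphs, as in \cite{LiuFJ}.
\end{rem}

Complex conjugation of the coefficients turns $f_V$ into an equivariant linear map $\overline f_V:\omega^f_{V,L^-}\rightarrow\Mor(X(V),A)_{\overline\iota}$. We normalize $Z^{\mathrm{Ku}}$ so that the identity of $U(H)(\R)$ corresponds to the CM point given by $H=L^-\oplus L$.

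\begin{prop}\label{divisor}
Let $n=\dim V\geq3$. There is a constant $C_0\neq0$ such that, for $\phi_1\in\omega^f_{V,L^-}$ and $\phi_2\in\omega^f_{V,L}$,
$$Z^{\mathrm{Ku}}(1,\phi_1\otimes\phi_2)=C_0\langle f_V(\phi_2),\overline f_V(\phi_1)\rangle\quad\text{in }\Pic(X(V)).$$
\end{prop}
\begin{proof}
The equality holds in cohomology by theorem \ref{known}(b). So the difference is an equivariant map from $\omega^f_{V,H}$ to the homologically trivial part of $\Pic(X(V))$. At each level, the Hecke algebra acts on this part through its image in $\mathrm{End}(H^1)$, as it does on the Picard variety of the compactification. If the map is non-zero, some $\omega(\mu',\varepsilon,\chi)$ is therefore a quotient of $\omega^f_{V,H}$.

By the theta correspondence for $(GL_2,GL_n)$ \cite{Mi}, its Satake parameter at almost every split place $v$ then contains $q^{(n-3)/2},q^{(n-5)/2},\dots,q^{-(n-3)/2}$. By theorem \ref{albanese}(a), this parameter is
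$$\mu'_vq^{(n-2)/2},\ \dots,\ \mu'_vq^{-(n-2)/2},\ \chi_v\mu_v'^{\,1-n}.$$
Comparing absolute values, we find that $n=3$ and $\chi_v=\mu_v'^{\,2}$ for almost all split $v$. This is impossible, since $\chi$ has finite order and $\mu'$ does not.
\end{proof}

\begin{prop}\label{swap}
Let $\dim V\geq 3$. The class
$$Z^{\mathrm{Ku}}(1,\phi_1\otimes\phi_2)\cdot\nu(f_V(\phi_3))\in\CH^2(X(V)\times A)$$
changes sign when $\phi_2,\phi_3\in\omega^f_{V,L}$ are exchanged.
\end{prop}
\begin{proof}
By proposition \ref{divisor}, it suffices to prove that
$$\langle f_2,f_1\rangle\langle f_3,f_4\rangle+\langle f_3,f_1\rangle\langle f_2,f_4\rangle=0\quad\text{in }\CH^2(Y)$$
for $f_2,f_3\in\Mor(Y,A)_\iota$ and $f_1,f_4\in\Mor(Y,A)_{\overline\iota}$. The $f_j$ are pulled back, along one morphism $Y\rightarrow A^k$, from elements of $\Hom(A^k,A)\otimes\C$ of the same types. On $A^k$ the expression is a polynomial in symmetric divisor classes. It vanishes in cohomology because $f_2^*\eta$ and $f_3^*\eta$ anticommute. By a theorem of O'Sullivan \cite{OS}, the subalgebra of the Chow ring of an abelian variety generated by symmetric divisors injects into cohomology.
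\end{proof}

\section{The mixed generating series}

Fix $r\geq1$ and an admissible space $V$ of dimension $n\geq r+2$. Put $X=X(V)$, $W=H^r\oplus L$ and $G=G_r=U(W)$. Let $K_\infty\subset G(\R)$ be the stabilizer of $(L^-)^r$.

We write $e_1,e_2$ for the bases of $L^-$ and $L$ in $H$, and $e_3$ for the basis of the last summand $L$ of $W$. The vectors $p=(e_1+e_2)/2$ and $p^*=e_2-e_1$ form a hyperbolic basis of $H$. Let $P\subset G$ be the stabilizer of $(Ep)^r$. Its Levi subgroup is $GL_r(E)\times U(L)$, and we write $\bm(a)$ for the elements of the first factor. Its unipotent radical consists of elements $\bn(w,s)$, with $w\in E^r$ and $s$ hermitian of size $r$.

Let $\bV$ be the adelic hermitian space which equals $V$ at the finite places and is positive definite at all infinite places. We realize $\omega=\omega_{\bV,W}$ in the mixed model, on Schwartz functions from $\bV^r$ to $\omega_{\bV,L}$. The group $U(L)$ acts on the values, and
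\begin{align*}
(\omega(\bm(a))\Phi)(x)&=\mu^n(\det a)\,|\det a|_E^{n/2}\,\Phi(xa),\\
(\omega(\bn(w,s))\Phi)(x)&=\psi(\tr sT(x))\,\rho(xw)\Phi(x).
\end{align*}
Here $T(x)$ is the Gram matrix of $x$, and $\rho$ is the action of the Heisenberg group on $\omega_{\bV,L}$. The vacuum vector is
$$\Phi_\infty(x)=e^{-\{T(x)\}}v_{\bV},\qquad\{T\}=\sum_\sigma\alpha_\sigma\tr T_\sigma,$$
for some constants $\alpha_\sigma>0$. It transforms under $K_\infty$ by a character $\kappa$, and it is killed by one half $\mathfrak{p}^-$ of the complexified tangent space of $G(\R)/K_\infty$.

A function on $G(\A)$ with these two properties is called \emph{holomorphic of weight $\kappa$}. For a compact open subgroup $K'\subset G(\A_f)$, let $\mathcal{M}(K')$ be the space of such functions on $G(F)\backslash G(\A)/K'$. It has finite dimension, by Koecher's principle.

Let $x\in V^r$ span a totally positive subspace $U$, possibly zero, and put $V'=U^\perp$. Then $\dim V'\geq2$. Embed $U\otimes\R$ isometrically in the infinite part of $\bV$, so that $\bV=U(\A)\oplus\bV'$ and $x\in\bV^r$. Define $\Lambda_U:\omega_{\bV,L}\rightarrow\Mor(X(V'),A)_\iota$ by
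$$\Lambda_U(\Phi_U\otimes\Phi'_\infty\otimes\phi')=\theta_{U,L}(\Phi_U)\,(\Phi'_\infty,v_{\bV'})\,f_{V'}(\phi').$$
This map is invariant under $\rho(U)$. It is also invariant under $U(L)(F)$, by theorem \ref{known}(a) and the uniqueness in proposition \ref{morphism}.

\begin{de}
Let $\phi\in\omega^f_{V,W}$ be fixed by $K$, and let $g\in G(\A)$. If $T=T(x)$ with $x$ as above, we define $Z_T(g,\phi)\in\CH^{r+1}(X\times A)$ as
$$\mathfrak{c}^{\,r-\dim U}\sum_{h}(i_h\times\mathrm{id}_A)_*\,\nu\Big(\Lambda_U\big((\omega(g,h)(\Phi_\infty\otimes\phi))(x)\big)\Big),$$
where $h$ runs through $U(V')(\A_f)\backslash U(V)(\A_f)/K$. For any other $T$ we put $Z_T=0$. The \emph{mixed generating series} is $Z(g,\phi)=\sum_TZ_T(g,\phi)$.
\end{de}

By Witt's theorem, $T$ determines $x$ up to $U(V)(F)$. As for Kudla's weighted cycles \cite{Ku}, the sum over $h$ is finite and is independent of $x$ and $K$.

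We fix $\phi$, a small group $K'$ which fixes $\phi$, and a linear form $\lambda$ on $\CH^{r+1}(X\times A)$. We put $z_T(g)=\lambda(Z_T(g,\phi))$. Implied constants may depend on these data.

\begin{prop}\label{formal}
(a) The function $z_T$ is holomorphic of weight $\kappa$ and right $K'$-invariant. We have $z_T(\bn(0,s)g)=\psi(\tr sT)z_T(g)$. If $\gamma\in P(F)$ has component $a\in GL_r(E)$, then $z_T(\gamma g)=z_{T[a]}(g)$.\\
(b) There are continuous functions $\vartheta_T(w,c)$ such that, for $\bn(w,s)\bm(a)\in P(\R)$ and $c\in G(\A_f)$,
$$|z_T(\bn(w,s)\bm(a)c)|=\Nm(\det aa^*)^{n/2}\,e^{-\{T[a]\}}\,|\vartheta_T(w,c)|.$$
If $r=1$, then $\vartheta_t(w,c)\exp(\sum_\sigma\beta_\sigma t_\sigma|w_\sigma|^2)$ is entire in $w$, for some constants $\beta_\sigma>0$ and a suitable identification $E\otimes\R=\C^d$.\\
(c) If $c\in G(\A_f)$ and $\omega(c)\phi=\sum_j\phi'_j\otimes\phi''_j$ in $\omega^f_{V,H^r}\otimes\omega^f_{V,L}$, then
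$$Z_T(gc,\phi)=\sum_jZ_T^{\mathrm{Ku}}(g,\phi'_j)\cdot\nu(f_V(\phi''_j))\quad\text{for }g\in U(H^r)(\A).$$
\end{prop}
\begin{proof}
Part (a) follows from the formulas of the mixed model, the properties of $\Phi_\infty$ and the invariance of $\Lambda_U$. The same formulas give (b), with $\vartheta_T(w,c)$ a continuous linear form evaluated on $\rho(xw)v_\bV$. In the Fock model this vector is a Gaussian in $w$ times a holomorphic function of $w$, for one of the two embeddings above each $\sigma$. Part (c) follows from (\ref{restriction}) and the projection formula.
\end{proof}

Choose a finite set $\cC$ with $G(\A_f)=P(F)\,\cC K'$. We record three consequences of (a), for $c$ in any fixed finite set.
\begin{itemize}
\item The $T$ with $\vartheta_T(\cdot,c)\neq0$ are totally positive semi-definite and lie in a fixed lattice.
\item The function $|\vartheta_T(\cdot,c)|$ is periodic, so it has a maximum $\|\vartheta_T\|_c$.
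\item This maximum is invariant under $T\mapsto T[a]$, for $a$ in a subgroup $\Gamma$ of finite index of $GL_r(\cO_E)$.
\end{itemize}

\medskip
Until the end of the proof of theorem \ref{rankone} we take $r=1$. We put
$$\mathsf{a}(m)=\max\{\|\vartheta_t\|_c\ :\ \Nm t\leq m^d,\ c\in\cC\}.$$
This is finite, since there are finitely many such $t$ modulo $\Gamma$.

Let $\|\cdot\|$ be the usual adelic height on $W(\A)$, invariant under $K_\infty K'$ and normalized by $\|av\|=|a|_E\|v\|$. Put $\htt(g)=\|g^{-1}p\|^{-1}$. This function is left $P(F)$-invariant. Modulo $P(F)$ on the left and $K_\infty K'$ on the right, every $g$ has the form
\begin{equation}\label{standard}
\bn(w,s)\bm(y^{1/2})c,\qquad c\in\cC,\quad y\text{ balanced},
\end{equation}
and then $\htt(g)\asymp\Nm y$. If $\gamma\in G(F)$ is not in $P(F)$, then $(\gamma^{-1}p,p)\in E^\times$, and the product formula gives $\htt(\gamma g)\htt(g)\ll1$. Therefore
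\begin{equation}\label{heights}
\htt(\gamma g)\ll\max(\htt(g),\htt(g)^{-1})\quad\text{for all }\gamma\in G(F).
\end{equation}

We first bound the coefficients at torsion points.

\begin{prop}\label{sturm}
Let $m$ be large and $B=m^{9/10}$. Let $\xi\in E$, and suppose that $b\xi\in\cO_E$ for some non-zero $b\in\cO_E$ with $|b_\sigma|\ll B^{1/2}$ for all $\sigma$. Then, for all $t$ and all $c\in\cC$,
$$|\vartheta_t(\xi,c)|\ll(1+\Tr t)^{dn}\,m^d\,\mathsf{a}(m/2).$$
\end{prop}
\begin{proof}
Put $g_0=\bn(\xi,0)_f^{-1}c$ and $\Omega=P(F)\,U(H)(\A)\,g_0K_\infty K'$. By proposition \ref{formal} and theorem \ref{known}(c), the series $z=\sum z_t$ converges absolutely on $\Omega$, and $g\mapsto z(gg_0)$ is automorphic on $U(H)$.

Call $(w,c')$ a \emph{cusp} of $\Omega$ if $c'\in\cC$ and $\bn(w,s)\bm(y^{1/2})c'\in\Omega$ for some $s,y$. Varying the infinite component in $U(H)(\A)$, we see that this then holds for all $s,y$. The pair $(\xi,c)$ is a cusp.

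The vector $\bn(\xi,0)p^*$ has coordinates which are fixed multiples of $1$, of $\xi$ or $\overline\xi$, and of $\xi\overline\xi$. So $b\,\bn(\xi,0)\bm(b^{-1})$ sends $p$ and $p^*$ into a fixed lattice. Hence
$$\|g_0^{-1}\bm(b^{-1})_fv\|\ll N_{E/\Q}(b)\|v\|\ll B^d\|v\|\quad\text{for }v\in H(\A).$$
Given $g\in U(H)(\A)$, reduction theory applied to $g\,\bm(b^{-1})_f$ gives $\gamma\in U(H)(F)$ with $\htt(\gamma g\,\bm(b^{-1})_f)\gg1$. Thus $\htt(\gamma gg_0)\geq\epsilon_0B^{-d}$, for a constant $\epsilon_0>0$. Define
$$S=\sup\{|z(gg_0)|\,\htt(gg_0)^{-n/2}\ :\ g\in U(H)(\A),\ \htt(gg_0)\geq\epsilon_0B^{-d}\}.$$
This is finite, because the Fourier expansions converge absolutely and only involve $t\geq0$. By (\ref{heights}),
$$|z(g)|\ll S\max(\htt(g),\htt(g)^{-1})^{n/2}\quad\text{on }\Omega.$$
Now $z_t$ is a Fourier coefficient of $z$ along the group $\bn(0,\A)$, which preserves $\Omega$ and the height. Taking $y_\sigma=(1+\Tr t)^{-1}$, we obtain
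\begin{equation}\label{hecke}
|\vartheta_t(w,c')|\ll S\,(1+\Tr t)^{dn}\quad\text{for every cusp }(w,c').
\end{equation}

Take a point occurring in the definition of $S$ and put it in the form (\ref{standard}). Then $y_\sigma\gg B^{-1}$ for all $\sigma$. We bound the terms of $z$ with $\Tr t\leq m/2$ by $\mathsf{a}(m/2)$, and the others by (\ref{hecke}). For a constant $\epsilon_1>0$, this gives
$$S\ll m^d\,\mathsf{a}(m/2)+S\sum_{\Tr t>m/2}(1+\Tr t)^{dn}e^{-\epsilon_1\Tr t/B}.$$
The last sum tends to $0$ as $m\rightarrow\infty$. So $S\ll m^d\mathsf{a}(m/2)$, and (\ref{hecke}) concludes.
\end{proof}

The points $\xi$ of proposition \ref{sturm} leave holes, for instance around $0$, which are large enough to contain the peak of a theta function of index $m$. The next statement says that every point can nevertheless be surrounded by a region where they are very dense.

\begin{prop}\label{diophantine}
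Let $B$ be large, $\varrho=B^{-1/2}$ and $w^0\in\C^d$. There are radii $\varrho_\sigma\in\{\varrho,3\varrho\}$ with the following property. If $\big||w_\sigma-w^0_\sigma|-\varrho_\sigma\big|\leq\varrho/2$ for all $\sigma$, there are $a',b'\in\cO_E$ such that, for all $\sigma$,
$$0<|b'_\sigma|\ll B^{1/2},\qquad|w_\sigma-(a'/b')_\sigma|\ll B^{-3/4}.$$
The constants depend only on $E$.
\end{prop}
\begin{proof}
By Minkowski's theorem there are $a,b\in\cO_E$, not both zero, such that all the numbers
$$l_\sigma=\max(|b_\sigma|,\ B^{1/2}|(bw^0-a)_\sigma|)$$
are $\ll B^{1/4}$. For $B$ large we have $b\neq0$. Multiply $(a,b)$ by an element of $E^\times$ so that $\mathfrak{d}=a\cO_E+b\cO_E$ lies in a fixed set of integral representatives of the class group. This increases $\prod l_\sigma$ by a bounded factor at most. Moreover $\prod l_\sigma\geq\prod|b_\sigma|\geq1$. After multiplying by a unit, we may assume that $(l_\sigma)$ is balanced. Then $1\ll l_\sigma\ll B^{1/4}$.

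Put $\varrho_\sigma=\varrho$ if $|w^0_\sigma-(a/b)_\sigma|\geq2\varrho$, and $\varrho_\sigma=3\varrho$ otherwise. Let $w$ be as in the statement and $\varepsilon=bw-a$. In both cases $\varrho l_\sigma/4\leq|\varepsilon_\sigma|\leq5\varrho l_\sigma$, so
$$B^{-1/2}\ll|\varepsilon_\sigma|\ll B^{-1/4}.$$

Let $C_1$ be a large constant. Choose an element of $\mathfrak{d}$ at bounded distance from $C_1B^{1/2}\varepsilon\in\C^d$, and write it as $a'b-ab'$. Adding an $\cO_E$-multiple of $(a,b)$ to $(a',b')$, we may assume that $|(b'w-a')_\sigma|\ll|\varepsilon_\sigma|$. The identity
$$b'\varepsilon=(a'b-ab')+b(b'w-a')$$
gives $b'_\sigma=C_1B^{1/2}+O(B^{1/2})$, with a constant independent of $C_1$. Hence $|b'_\sigma|\asymp B^{1/2}$, and $|w_\sigma-(a'/b')_\sigma|\ll|\varepsilon_\sigma|B^{-1/2}\ll B^{-3/4}$.
\end{proof}

\begin{prop}\label{convergence}
We have $\mathsf{a}(m)\leq\exp(O(m^{1/10}))$. In particular $z=\sum z_t$ converges absolutely and locally uniformly on $G(\A)$.
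\end{prop}
\begin{proof}
Let $\Nm t=m^d$ with $m$ large, and $c\in\cC$. Using $\Gamma$ we may assume that $t_\sigma\asymp m$. Let $w^0$ be a point where $|\vartheta_t(\cdot,c)|$ is maximal, and put $Q(w)=\sum\beta_\sigma t_\sigma|w_\sigma|^2$. The difference $Q(w)-Q(w-w^0)$ is the real part of an affine function. So there is an entire function $\Theta$ with
$$|\Theta(w)|=e^{Q(w-w^0)}|\vartheta_t(w,c)|.$$
Put $B=m^{9/10}$ and $\varrho=B^{-1/2}$. On the polydisc of centre $w^0$ and radius $4\varrho$ we have $Q(w-w^0)\ll m^{1/10}$. At the points $a'/b'$ of proposition \ref{diophantine} lying in this polydisc, proposition \ref{sturm} gives
$$|\Theta|\leq S_0,\qquad S_0=\exp(O(m^{1/10}))\,\mathsf{a}(m/2).$$

For $0\leq u\leq\varrho/2$, let $N(u)$ be the maximum of $|\Theta|$ on the set where $\big||w_\sigma-w^0_\sigma|-\varrho_\sigma\big|\leq u$ for all $\sigma$. Every point of this set is within $\delta\asymp B^{-3/4}$ of some $a'/b'$, in each coordinate. We bound the derivatives of $\Theta$ on the segment joining them by Cauchy's inequality, on discs of radius $2d\delta$. As long as $u+(2d+1)\delta\leq\varrho/2$, we find
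$$N(u)\leq S_0+\tfrac12N(u+(2d+1)\delta).$$
We can iterate this $j\asymp\varrho/\delta\asymp m^{9/40}$ times. The maximum principle on the polydisc of radii $\varrho_\sigma$ gives
$$\|\vartheta_t\|_c=|\Theta(w^0)|\leq N(0)\leq2S_0+2^{-j}\exp(O(m^{1/10}))\,\|\vartheta_t\|_c.$$
As $9/40>1/10$, we get $\|\vartheta_t\|_c\leq4S_0$ for $m$ large. Thus $\mathsf{a}(m)\leq\exp(O(m^{1/10}))\,\mathsf{a}(m/2)$ for $m$ large, and the bound follows by iteration. Convergence follows from proposition \ref{formal}(b), since $(\Nm t)^{1/d}\leq\Tr t$.
\end{proof}

\begin{theo}\label{rankone}
For $r=1$ and $n\geq3$, the function $z$ belongs to $\mathcal{M}(K')$.
\end{theo}
\begin{proof}
We know that $z$ is holomorphic of weight $\kappa$ and left $P(F)$-invariant. Let $\tau\in G(F)$ fix $e_1$ and exchange $e_2$ and $e_3$. Then $\tau_\infty\in K_\infty$. On
$$\omega^f_{V,W}=\omega^f_{V,L^-}\otimes\omega^f_{V,L}\otimes\omega^f_{V,L},$$
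the operator $\omega(\tau_f)$ is a scalar multiple of the exchange of the last two factors, because both induce the same automorphism of the Heisenberg group. By propositions \ref{formal}(c) and \ref{swap}, there is therefore a constant $\zeta\neq0$ such that
$$R(g)=z(\tau g)-\zeta z(g)$$
vanishes on $G(\A_f)$.

The function $R$ is holomorphic of weight $\kappa$. It is left invariant under the rational points of $\mathsf{T}=P\cap\tau P\tau$. This group is the torus which stabilizes the two isotropic lines spanned by $e_1+e_2$ and $e_1+e_3$. Since $\mathsf{T}(F)$ is dense in $\mathsf{T}(\R)$, the function $R$ vanishes on $\mathsf{T}(\R)\times G(\A_f)$.

The torus $\mathsf{T}$ is diagonal in the basis $e_1+e_2$, $e_1+e_3$, $e_1+e_2+e_3$. In this basis $e_1$ has coordinates $(1,1,-1)$, none of which is zero. Hence the orbit of the base point $[e_1]$ under the complexification of $\mathsf{T}(\R)$ is open in $\mathbb{P}^2(\C)^d$. A germ of holomorphic function on a complex torus which vanishes on a real form is zero. So, for each element of $G(\A_f)$, the function $R$ vanishes near the base point of the product of balls $G(\R)/K_\infty$. It follows that $R=0$.

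By the Bruhat decomposition, $P(F)$ and $\tau$ generate $G(F)$. If $z\neq0$, then $G(F)$ acts on $z$ by a character which is trivial on $P(F)$. The conjugates of $P(F)$ generate $G(F)$, so this character is trivial.
\end{proof}

We return to an arbitrary $r$. Let $W_1\subset W$ be the sum of the first copy of $H$ and of the last line $L$, so that $G_1=U(W_1)\subset G$. Let $N'$ be the unipotent radical of the stabilizer of the last $r-1$ copies of $Ep$. For $T'$ hermitian of size $r-1$, let $z^{T'}$ be the sum of the $z_T$ over the matrices $T$ with lower right block $T'$.

\begin{prop}\label{partial}
The series $z^{T'}$ converges absolutely and locally uniformly. It is left invariant under $N'(F)G_1(F)$.
\end{prop}
\begin{proof}
We may assume that $T'=T(x')$, where $x'\in V^{r-1}$ spans a totally positive space $U'$. Put $V''=U'^\perp$. Then $\dim V''\geq n-r+1\geq3$. The matrices $T$ which occur are the Gram matrices of the $(y+x'',x')$, with $y\in U'$ and $x''\in V''$ zero or totally positive. They correspond bijectively to the pairs $(y,t)$, where $t=(x'',x'')$.

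In the definition of $Z_T$, write $h=h''h'$. Here $h''\in U(V'')(\A_f)$, and $h'$ runs through $U(V'')(\A_f)\backslash U(V)(\A_f)/K$. Put
$$\Psi=(\omega(g,h')(\Phi_\infty\otimes\phi))(\cdot,x')\in\omega_{\bV,W_1}=\omega_{U',W_1}\otimes\omega_{\bV'',W_1}.$$
It vanishes for all but finitely many $h'$. Use the Iwasawa decomposition
$$G(\R)=N'(\R)\,GL_{r-1}(E\otimes\R)\,G_1(\R)K_\infty,$$
and let $g_1\in G_1(\R)$ be a component of $g_\infty$. The group $N'$ acts on $\Psi$ through the Heisenberg group of $U'\otimes W_1$. So $\Psi$ is a finite sum of tensors $\Psi'\otimes\omega(g_1)(\Phi''_\infty\otimes\phi'')$, where $\Phi''_\infty$ is the vacuum for $\bV''$.

The theta distribution of $U'\oplus Ex''$ is the product of those of $U'$ and $Ex''$. Hence such a tensor contributes to $z^{T'}$ the product
$$\Big(\sum_{y\in U'}\theta_{U',L}(\Psi'(y))\Big)\cdot\sum_t\lambda\Big(\mathfrak{c}^{\,r-1-\dim U'}(i_{h'}\times\mathrm{id}_A)_*Z''_t(g_1,\phi'')\Big),$$
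where $Z''$ is the mixed series of $V''$ on $G_1$. The first factor is the theta series $\theta_{U',W_1}(\Psi')$. The second is covered by proposition \ref{convergence} and theorem \ref{rankone}. This gives the convergence. Replacing $g$ by $\gamma g$, with $\gamma\in G_1(F)$, replaces $\Psi$ by $\omega(\gamma)\Psi$ and changes neither factor. Invariance under $N'(F)$ follows from proposition \ref{formal}(a).
\end{proof}

\begin{prop}\label{growth}
For each $c\in G(\A_f)$ we have $\|\vartheta_T\|_c\ll(1+\Tr T)^{O(1)}$.
\end{prop}
\begin{proof}
We argue by induction on $r$, using the reduction theory of hermitian forms \cite{Bo}. Up to $\Gamma$ and a finite set of changes of basis, a definite $T$ is \emph{reduced}:
$$T=u^*\,\mathrm{diag}(s_1,\dots,s_r)\,u,$$
with $u$ lower unipotent and bounded, each $s_i$ balanced, and $s_1\gg\dots\gg s_r$. As $T$ lies in a fixed lattice, $s_r\gg1$. The changes of basis only enlarge the finite set of elements $c$ under consideration.

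A singular $T$ is equivalent in the same way to $\mathrm{diag}(T_1,0)$, with $T_1$ reduced of size $r_1<r$. The diagonal entries of $T_1$ are comparable to its successive minima, so $\Tr T_1\ll\Tr T$. On $G_{r_1}(\A)c$, the coefficient of index $\mathrm{diag}(T_1,0)$ is the coefficient of index $T_1$ for $G_{r_1}$, the function $(\omega(c)\phi)(\cdot,0)$ and the linear form $\lambda(\mathfrak{c}^{\,r-r_1}\,\cdot)$. So the induction hypothesis settles the singular case.

For $T$ definite put $\Delta(T)=\Nm\det T$. Let $\mathsf{b}(\Delta)$ be the maximum of $\|\vartheta_T\|_c$ for $c\in\cC$ and $T$ definite with $\Delta(T)\leq\Delta$. Replacing $\cC$ by a larger finite set changes $\mathsf{b}$ and its argument by bounded factors only. Let $T$ be reduced, with lower right block $T'$ and with $s_1\asymp m$ large. Then
$$\Tr T\ll m,\qquad\Delta(T)^{1/rd}\ll m\ll\Delta(T)^{1/d}.$$

Put $J=N'G_1$, and define the height on $J(\A)c$ through the projection to $G_1(\A)$. Modulo $(J\cap P)(F)$ and $K_\infty K'$, every point of $J(\A)c$ has the form
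$$g=\bn(w,s)\,\bm\begin{pmatrix}y^{1/2}&0\\ uy^{1/2}&1\end{pmatrix}c',$$
with $y$ balanced, $u$ and $w$ bounded, and $c'$ in a fixed finite subset of $J(\A_f)c$ containing $c$. Let $\tilde T$ have lower right block $T'$, and write $\tilde T_u$ for its value on the column $(1,u)$. For all $u$ and $y$,
$$|z_{\tilde T}(g)|=e^{-\{T'\}}\,\Nm(y)^{n/2}\,e^{-\{y\tilde T_u\}}\,|\vartheta_{\tilde T}(w,c')|.$$
The minimum of $\tilde T_u$ over $u$ is $\tilde s=\det\tilde T/\det T'$.

Choose $\epsilon_0>0$ so that every orbit of $G_1(F)$ contains a point of height at least $\epsilon_0$. Let $S$ be the supremum of $e^{\{T'\}}|z^{T'}|\htt^{-n/2}$ on the points of $J(\A)c$ of height at least $\epsilon_0$. It is finite by proposition \ref{partial}. We argue as for (\ref{hecke}), using the invariance of $z^{T'}$, the inequality (\ref{heights}) and the minimizing value of $u$. This gives
\begin{equation}\label{hecke2}
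\|\vartheta_{\tilde T}\|_{c'}\ll S\,(1+\Tr\tilde s)^{dn}.
\end{equation}

For bounded $u$ we have $\Tr\tilde s\leq\Tr\tilde T_u$ and $\Tr\tilde T\ll\Tr\tilde T_u+m$. So the number of $\tilde T$ with $\Tr\tilde T_u\leq k$ is $\ll(k+m)^{dr^2}$. By (\ref{hecke2}), the terms with $\Tr\tilde T_u>m^{1/2}$ contribute at most $S/2$ to $S$, for $m$ large. There remain $m^{O(1)}$ terms. Each of them is either singular, of trace $\ll m$, or satisfies
$$\Delta(\tilde T)\ll m^{-d/2}\Delta(T)\ll\Delta(T)^{1-1/2r}.$$
This bounds $S$. Applying (\ref{hecke2}) to $T$, we conclude that
$$\mathsf{b}(\Delta)\leq\Delta^{O(1)}\big(1+\mathsf{b}(\Delta^{1-1/3r})\big)$$
for $\Delta$ large. By iteration $\mathsf{b}(\Delta)\leq\Delta^{O(1)}$, and the proposition follows.
\end{proof}

We can now prove the main result.

\begin{theo}\label{main}
Let $E$ be a CM field, $r\geq1$, and $V$ an admissible hermitian space of dimension $n\geq r+2$. Let $\phi\in\omega^f_{V,W}$ be fixed by $K\times K'$. Then the cycles $Z_T(g,\phi)$, for all $T$ and $g$, span a finite-dimensional space, and
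$$Z(\cdot,\phi)\in\mathcal{M}(K')\otimes\CH^{r+1}(X_K\times A).$$
\end{theo}
\begin{proof}
By propositions \ref{growth} and \ref{formal}(b), the series $z=\sum z_T$ converges absolutely and locally uniformly. It is left invariant under $P(F)$ and, by proposition \ref{partial}, under $G_1(F)$. These groups generate $G(F)$, because $P$ is a maximal parabolic subgroup which does not contain $G_1$. Hence $z\in\mathcal{M}(K')$ for every $\lambda$.

The kernel of the linear map $\lambda\mapsto z$ is the annihilator of the span of the $Z_T(g,\phi)$. As $\mathcal{M}(K')$ has finite dimension, so has this span.
\end{proof}

\section{The cycles of an automorphic form}

We keep the hypotheses of theorem \ref{main}. We first identify the cohomological realization of the series.

\begin{prop}\label{class}
Up to a non-zero constant, the cohomology class of $Z(g,\phi)$ is the exterior product of $\overline\eta$ with the class of the theta series of $(\varphi_V\wedge\overline\varphi_V)^{\wedge r}\wedge\varphi_V\otimes\phi$ at $g$.
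\end{prop}
\begin{proof}
Both are continuous functions on $G(F)\backslash G(\A)$. They agree on $G(\A_f)$, by proposition \ref{formal}(c) and theorem \ref{known}(b). Finally, $G(F)G(\A_f)$ is dense in $G(\A)$.
\end{proof}

\begin{de}
Let $\mathsf{f}$ be a holomorphic cusp form of weight $\kappa$ on $G$, and $\phi\in\omega^f_{V,W}$. The \emph{arithmetic theta lift} of $\mathsf{f}$ is
$$\Theta(\phi,\mathsf{f})=\int_{G(F)\backslash G(\A)}Z(g,\phi)\,\overline{\mathsf{f}(g)}\,dg\ \in\ \CH^{r+1}(X\times A).$$
\end{de}

The integral makes sense by theorem \ref{main}.

\begin{theo}
Let $\pi_f$ be an irreducible $G(\A_f)$-module of holomorphic cusp forms of weight $\kappa$.\\
(a) The lift defines a $U(V)(\A_f)$-equivariant map
$$(\omega^f_{V,W}\otimes\pi_f^\vee)_{G(\A_f)}\rightarrow\CH^{r+1}(X\times A).$$
Thus the cycles attached to $\pi_f$ form a quotient of the big theta lift of $\pi_f$.\\
(b) If $n=2r+1$, these cycles are homologically trivial.
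\end{theo}
\begin{proof}
We have $Z(gc,\phi)=Z(g,\omega(c)\phi)$ for $c\in G(\A_f)$, and $Z(g,\cdot)$ is $U(V)(\A_f)$-equivariant. This gives (a).

Under $G(F_{\sigma_1})$, a non-zero form in $\pi_f$ generates the irreducible unitary module of lowest weight $\kappa$. This is also the module generated by the vacuum, so it occurs in the theta correspondence with the compact group $U(n,0)$. By a theorem of Paul \cite{Pa}, an irreducible representation of a real unitary group in $n$ variables occurs in the correspondence with exactly one signature of total dimension $n$. So this module does not occur with $U(n-1,1)$, and the classical theta lift of $\pi_f$ to $U(V)$ is zero. We conclude by proposition \ref{class}.
\end{proof}

For $r=1$ and $n=3$, this attaches to a Picard cusp form of weight $\kappa$ homologically trivial cycles of codimension two on the product of a Picard surface and $A$.

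We end with the question of idempotents. Fix $K$ and $K'$. Let $\mathcal{Z}\subset\CH^{r+1}(X_K\times A)$ be the span of the $Z_T(g,\phi)$, for all $T$, all $g$ and all $\phi$ fixed by $K\times K'$. Let $\mathfrak{H}$ be the spherical Hecke algebra of $U(V)$ away from $2$ and from the places where one of our data is ramified.

\begin{coro}
The algebra $\mathfrak{H}$ acts on $\mathcal{Z}$ through a finite-dimensional quotient. For every system of eigenvalues, there is an element of $\mathfrak{H}$ which acts as the projector onto the generalized eigenspace both on $H^*(X_K)$ and on $\mathcal{Z}$.
\end{coro}
\begin{proof}
Let $\mathfrak{H}'$ be the spherical Hecke algebra of $G$ at the same places. By Howe's theorem on unramified dual pairs (\cite[theorem 7.1]{Ho}, see also \cite[chapter 5]{MVW}), $\mathfrak{H}$ and $\mathfrak{H}'$ have the same image in the endomorphisms of $(\omega^f_{V,W})^{K\times K'}$. The annihilator of $\mathcal{M}(K')$ has finite codimension in $\mathfrak{H}'$. If $\mathsf{h}'$ belongs to it, then $Z(\cdot,\omega(\mathsf{h}')\phi)=0$ by theorem \ref{main}. So an ideal of finite codimension of $\mathfrak{H}$ kills $\mathcal{Z}$. The image of $\mathfrak{H}$ in the endomorphisms of $H^*(X_K)\oplus\mathcal{Z}$ is then a finite product of local algebras, and we lift its idempotents to $\mathfrak{H}$.
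\end{proof}

\end{document}
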